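# LONG TIME DYNAMICS FOR THE FOCUSING CUBIC NLS ON THE PRODUCT SPACE $\mathbb R\times\mathbb T^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the long time behavior of all the global solutions of the focusing cubic NLS on $\mathbb R\times\mathbb T^3$ obtained by Yu–Yue–Zhao [24]. Each has an asymptotic distribution of velocities, and resolves into non-radiating solutions and a decaying remainder. No symmetry or spatial decay is assumed. The proof rests on an almost monotonicity formula for large solutions of focusing NLS with an arbitrary power. The formula also gives the $H^1$ stability of multi-solitons, on $\mathbb R\times\mathbb T^3$ and for every mass-subcritical pure power on $\mathbb R^d$, under the Martel–Merle–Tsai condition on the speeds. For mass-critical and intercritical powers in every dimension, we show that an $H^1$-bounded solution is asymptotically a free wave outside finitely many rays.

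## 1. Introduction

Our subject is the behavior as $t\to\infty$ of large solutions to the focusing cubic nonlinear Schrödinger equation (NLS)

$$(i\partial_t+\Delta)u=-|u|^2u,\qquad u(0)=u_0\in H^1(\mathbb R\times\mathbb T^3),\tag{1.1}$$

where $\mathbb T=\mathbb R/2\pi\mathbb Z$. It belongs to the family

$$(i\partial_t+\Delta)u=-|u|^\alpha u,\qquad (x,y)\in\mathbb R^m\times\mathbb T^n,\quad d=m+n.\tag{1.2}$$

We treat two cases together:

- **(W)** the waveguide problem (1.1);
- **(E)** the Euclidean problem: $n=0$, $d\ge1$, $\alpha>0$ and $(d-2)\alpha<4$.

The flow conserves

$$\text{Mass:}\quad M(u)=\int|u|^2,\qquad\qquad\text{Energy:}\quad E(u)=\int\frac12|\nabla u|^2-\frac{|u|^{\alpha+2}}{\alpha+2}.$$

Following the defocusing result of Ionescu–Pausader [8], Yu–Yue–Zhao [24] proved that a solution of (1.1) is global if

$$\sup_t\|\nabla u(t)\|_{L^2}<\|\nabla W\|_{L^2(\mathbb R^4)},\tag{1.3}$$

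where $W$ is the Euclidean ground state. They left open how these solutions behave. With one unbounded direction the cubic term is long range, and there are solitons of arbitrarily small $H^1$ norm. Thus there is no scattering threshold of the kind found for other waveguides in [13]. Hani–Pausader–Tzvetkov–Visciglia [6] proved modified scattering for data that are small in a weighted space, a hypothesis that excludes solitons.

On $\mathbb R^d$, Tao decomposed bounded solutions into a free wave and a bound part, for radial cubic NLS when $d=3$ [20] and without symmetry when $d\ge5$ [21]. Liu–Soffer [12] treated general radial problems. Soffer–Wu [19] constructed the free part in great generality, and localized the remainder when the interaction is localized. A recurring obstacle is the lack of a monotonicity formula for focusing NLS like the one that Martel–Merle [14] use for KdV. Martel–Merle–Tsai [15] found one near a sum of solitons, provided that the nonlinearity is flat at the origin.

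We need two definitions to state our results.

**Definition 1.1.** A solution $u\in C(I;H^1)$ is *bounded* (by $A$) if $\sup_I\|u(t)\|_{H^1}\le A$ and, in case (W), also $\|u\|_{L^6(J\times\mathbb R\times\mathbb T^3)}\le A$ for every interval $J\subset I$ with $|J|\le1$.

A distributional solution $U\in L^\infty(\mathbb R;H^1)\cap C(\mathbb R;L^2)$ is *non-radiating with velocity $v$* if

$$\lim_{\Lambda\to\infty}\ \sup_{t\in\mathbb R}\int_{|x-vt|\ge\Lambda(1+|t|)^\sigma}|U(t)|^2=0.\tag{1.4}$$

Here $\sigma=7/8$ in case (W). In case (E), $\sigma<1$ is given by (2.3).

Every solution satisfying (1.3) is bounded (Lemma 2.1). Condition (1.4) says that all the mass of $U$ travels at one velocity, in the past and in the future.

**Theorem 1.2** (Resolution into non-radiating solutions)**.** *Let $u$ be a bounded solution of (1.1) on $[0,\infty)$, and let $2<q<4$.*

**Part (i)** *There is a positive measure $\mu$ on $\mathbb R$, of total mass $M(u)$, such that for every bounded continuous $\zeta$,*

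$$\lim_{t\to\infty}\int\zeta(x/t)|u(t)|^2=\int\zeta\,d\mu.\tag{1.5}$$

**Part (ii)** *Let $v_1,v_2,\dots$ be the atoms of $\mu$, if any. There are $\ell(t)=o(t)$ and $N(t)\to\infty$ such that, for large $t$, the regions $\Omega_j(t)=\{|x-v_jt|\le\ell(t)\}$ with $j\le N(t)$ are disjoint, and $\int_{\Omega_j(t)}|u|^2\to\mu(\{v_j\})$ for each $j$. On the complement $\Omega_{\rm rad}(t)$ of their union we have, for every $L$,*

$$\|u(t)\|_{L^q(\Omega_{\rm rad}(t))}\to0,\qquad\frac1T\int_T^{2T}\!\!\int_{\Omega_{\rm rad}(t)\cap\{|x|\le Lt\}}\Big|\partial_xu-\frac{ix}{2t}u\Big|^2\to0.$$

**Part (iii)** *Every sequence $t_n\to\infty$ has a subsequence along which*

$$u(t_n)=\sum_{k\le J}U_k(0,x-x_{k,n},y)+r_n^J,\qquad\lim_{J\to\infty}\limsup_{n\to\infty}\|r_n^J\|_{L^q}=0.$$

*The family $(U_k)$ may be finite or empty. Each $U_k$ is a nonzero non-radiating solution whose velocity is $\lim_nx_{k,n}/t_n$, an atom of $\mu$. Moreover $|x_{k,n}-x_{l,n}|\to\infty$ for $k\ne l$.*

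**Remark 1.3.** Part (iii) holds along every sequence of times. One cannot replace "non-radiating solutions" by "solitary waves", because the Satsuma–Yajima breathers [18] are $y$-independent solutions of (1.1) with arbitrarily small norm. We do not classify the non-radiating solutions, and we do not prove modified scattering on $\Omega_{\rm rad}$. Thus Theorem 1.2 is a weak form of soliton resolution.

Let $Q_\omega$ be the positive radial decaying solution of $-\Delta Q+\omega Q=Q^{\alpha+1}$ on $\mathbb R^m$. In case (W) it is the line soliton $\sqrt{2\omega}\operatorname{sech}(\sqrt\omega x)$. Given distinct velocities $v_1,\dots,v_K\in\mathbb R^m$, we call positions $x_1,\dots,x_K$ *$L$-outgoing* if, for some $b\in\mathbb R^K$,

$$v_j\cdot x_j+b_j\ge v_k\cdot x_j+b_k+L\qquad(j\ne k).\tag{1.6}$$

When $m=1$, this holds if the $x_j$ are far apart and ordered like the $v_j$. In any dimension it holds for $x_j=x_j^0+v_jt_0$ with $t_0$ large, by taking $b_j=-t_0|v_j|^2/2$.

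**Theorem 1.4** (Stability of multi-solitons)**.** *In case (W) let $0<\omega_j<1/3$. In case (E) let $0<\alpha<4/d$ and $\omega_j>0$. Assume*

$$|v_j-v_k|^2>4|\omega_j-\omega_k|\qquad(j\ne k).\tag{1.7}$$

*For every $\epsilon>0$ there are $\delta,L>0$ with the following property. If the $x_j$ are $L$-outgoing, $\gamma_j^0\in\mathbb R$, and*

$$\Big\|u_0-\sum_{j=1}^Ke^{i\gamma_j^0+iv_j\cdot x/2}Q_{\omega_j}(x-x_j)\Big\|_{H^1}\le\delta,$$

*then $u$ exists for all $t\ge0$, and there are $C^1$ functions $\gamma_j,X_j$ such that*

$$\Big\|u(t)-\sum_{j=1}^Ke^{i\gamma_j(t)+iv_j\cdot x/2}Q_{\omega_j}(x-X_j(t))\Big\|_{H^1}+\sum_j|\dot X_j(t)-v_j|\le\epsilon\qquad(t\ge0).$$

**Remark 1.5.** Condition (1.7) is the one-dimensional speed condition of [15], and we do not remove it. It is automatic when the frequencies are equal. The flatness assumption in [15] excludes all the pure powers of Theorem 1.4. To our knowledge, stability in the energy space was known for a pure power only in the integrable case; see [10]. The asymptotic stability theorems [16, 17] require flatness, spectral assumptions and localized perturbations. Theorem 1.4 does not assume (1.3).

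**Theorem 1.6** (Euclidean resolution)**.** *Let $u$ be a bounded solution on $[0,\infty)$ in case (E).*

**Part (i)** *There is a measure $\mu$ on $\mathbb R^d$ satisfying (1.5). Every nonzero weak limit of $u(t_n+t,x_n+x)$ with $t_n\to\infty$ is non-radiating, and its velocity is an atom of $\mu$.*

**Part (ii)** *If $\alpha\ge4/d$, there are $u_+\in H^1$ and a finite set $\mathcal V\subset\mathbb R^d$ such that, for every $\delta>0$,*

$$\lim_{t\to\infty}\int_{\operatorname{dist}(x/t,\mathcal V)\ge\delta}|u(t)-e^{it\Delta}u_+|^2\,dx=0.$$

All three theorems come from one convexity estimate. On the waveguide it has the following consequence. With $\psi(x)=(1+e^{-x})^{-1}$, every bounded solution satisfies, uniformly in $a$ and in $t_1\le t_2$,

$$\mathcal I(t_2)\ge\mathcal I(t_1)-C\ell^{-1/9},\qquad\mathcal I(t)=\int\psi\Big(\frac{x-a-ct}{\ell}\Big)\big(2\operatorname{Im}\bar u\,\partial_xu-c|u|^2\big),\quad\ell\ge1.$$

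The argument differs from a localized virial computation in three respects.

**(1) The solution chooses the cut.** The focusing term has the wrong sign at the cut $x=a+ct$, and it need not be integrable in time there. We maximize over the position of the cut, with a quadratic penalty. A maximum preserves convexity in time, and the second order condition forces the mass density at the cut to be small.

**(2) An average over cuts.** We also average over the center of the penalty. The map from the cut back to the center does not expand volume, so this gains a full power of the averaging length.

**(3) A summation over scales.** The defect of convexity on a time interval of length $h$ is $O(h^\sigma)$ with $\sigma<1$. The resulting errors in the slopes are summable over dyadic scales.

Convex weights that ignore the interior of clusters go back to Graf [5]. Asymptotic velocities are a basic tool of $N$-body scattering; see Dereziński [4]. Virial multipliers adapted to the mass distribution were recently used for blow-up by Yang [23]. The volume comparison in (2) is familiar from viscosity solutions [9].

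Section 2 contains the preliminaries and Section 3 the convexity estimate. We prove Theorem 1.2 and Theorem 1.6(i) in Section 4, Theorem 1.4 in Section 5, and Theorem 1.6(ii) in Section 6.

## 2. Preliminaries

### 2.1. Notations

Implicit constants may depend on $d$, $\alpha$, the bound $A$, and a fixed finite list of velocities. We write

$$\mathbf p=2\operatorname{Im}(\bar u\nabla_xu),\qquad D=-i\nabla_x,\qquad\mathcal D=2D-x/t.$$

A *unit cell* is a set $\mathsf C=(k+[0,1)^m)\times\mathbb T^n$ with $k\in\mathbb Z^m$. Put $\beta=\min(1/2,2/d,\alpha/2)$. By the Hölder and Sobolev inequalities,

$$\int_{\mathsf C}|f|^{2+2\beta}\lesssim\|f\|_{L^2(\mathsf C)}^{2\beta}\|f\|_{H^1(\mathsf C)}^2.\tag{2.1}$$

Let $s=6$ in case (W). In case (E), fix a finite $s>\alpha+2$ with $H^1\subset L^s$. A bounded solution satisfies

$$\int_J\int|u|^s\lesssim|J|\qquad(|J|\ge1).\tag{2.2}$$

Define $\vartheta\in(0,1]$ by $\alpha+2=\vartheta(2+2\beta)+(1-\vartheta)s$, and set

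$$\sigma=\frac{2+\beta\vartheta}{2+2\beta\vartheta}\in\Big(\frac12,1\Big).\tag{2.3}$$

In case (W), $\beta=1/2$, $\vartheta=2/3$ and $\sigma=7/8$.

### 2.2. Cauchy theory

For case (E) we use the standard subcritical theory [2]. For case (W), let $\|u\|_{Z(J)}^4=\sum_NN^2\|P_Nu\|_{L^4(J\times\mathbb R\times\mathbb T^3)}^4$ for $|J|\le1$. We use two results.

- [24, Theorem 4.3]: if $\|e^{it\Delta}u_0\|_{Z(J)}$ is small in terms of a bound for $\|u_0\|_{H^1}$, the solution exists on $J\ni0$ with bounded $H^1$ and $Z$ norms. Also $\|e^{it\Delta}f\|_{Z(J)}\lesssim\|f\|_{H^1}$.
- [24, Theorems 1.2 and 6.1]: a solution satisfying (1.3) is global, and its $Z$ norms on unit intervals are uniformly bounded.

**Lemma 2.1.** *In case (W), $\|u\|_{L^6(J\times\mathbb R\times\mathbb T^3)}^6\lesssim\|u\|_{L^\infty H^1}^2\|u\|_{Z(J)}^4$. In particular, (1.3) implies that $u$ is bounded.*

*Proof.* Let $g=\sup_NN^{1/2}|P_Nu|$ and $B=\|u\|_{L^\infty H^1}$. Then $\|g\|_{L^4}\le\|u\|_Z$. Bernstein's inequality gives $|u|\lesssim\sum_N\min(NB,N^{-1/2}g)\lesssim B^{1/3}g^{2/3}$. ∎

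### 2.3. Virial identities

For bounded Lipschitz $f=f(x)$,

$$\frac d{dt}\int f|u|^2=\int\nabla f\cdot\mathbf p.\tag{2.4}$$

For smooth $f$ with bounded derivatives of orders one to four,

$$\frac d{dt}\int\nabla f\cdot\mathbf p=4\int\nabla^2f(\nabla_xu,\nabla_x\bar u)-\int\Delta^2f\,|u|^2-\frac{2\alpha}{\alpha+2}\int\Delta f\,|u|^{\alpha+2}.\tag{2.5}$$

These identities follow by mollification. To pass to the limit in the nonlinear term, use $|u|^3\in L^2_{t,x,y}$ locally in time in case (W), and the Strichartz bound for $\nabla u$ in case (E).

### 2.4. Ground state structure

Let $S_\omega=E+\frac\omega2M$ and $\langle f,g\rangle=\operatorname{Re}\int f\bar g$.

**Lemma 2.2.** *Let $\alpha,\omega$ be as in Theorem 1.4, and $Q=Q_\omega$. If $\|\varepsilon\|_{H^1}$ is small and $\langle\varepsilon,iQ\rangle=\langle\varepsilon,\nabla_xQ\rangle=0$, then*

$$S_\omega(Q+\varepsilon)-S_\omega(Q)\ge c\|\varepsilon\|_{H^1}^2-C|M(Q+\varepsilon)-M(Q)|^2.$$

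*Proof.* On $\mathbb R^m$, the Hessian of $S_\omega$ at $Q$ is $H^1$-coercive on the orthogonal complement of $Q$, $iQ$ and $\nabla Q$ [11, 22]. In case (W), the one-dimensional Hessian is bounded below by $-3\omega$. A nonzero Fourier mode in $y$ adds at least $1>3\omega$, so coercivity persists. Now use Taylor's formula and $2\langle\varepsilon,Q\rangle=M(Q+\varepsilon)-M(Q)-\|\varepsilon\|_2^2$. ∎

## 3. Convexity and monotonicity

Let $u$ be a bounded solution on an interval $I\ni0$, and write $M=M(u)$. Fix $v_1,\dots,v_K\in\mathbb R^m$. For $b\in\mathbb R^K$ and $r>0$, put

$$f_0(x,b)=\max_j(v_j\cdot x+b_j),\qquad f_r(x,b)=r\log\sum_je^{(v_j\cdot x+b_j)/r}.$$

The integral $\int f_r|u|^2$ may diverge, so for $r\ge0$ we renormalize it:

$$\Gamma_r(t,b)=\int\big(f_r(x,b)-f_0(x,0)\big)|u(t)|^2+\int_0^t\!\!\int\nabla_xf_0(x,0)\cdot\mathbf p.$$

By (2.4), $\partial_t\Gamma_r=\int\nabla_xf_r\cdot\mathbf p$. The function $\Gamma_r$ is Lipschitz in $(t,b)$ and convex in $b$, and $0\le\Gamma_r-\Gamma_0\le Mr\log K$.

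### 3.1. The second derivative

For $r\ge1$, let

$$\varphi_j=\partial_{b_j}f_r=\frac{e^{(v_j\cdot x+b_j)/r}}{\sum_ke^{(v_k\cdot x+b_k)/r}},\qquad w=\sum_{j\ne k}\varphi_j\varphi_k\le1.$$

The second derivative of $f_r$ in the direction $(\xi,\eta)\in\mathbb R^m\times\mathbb R^K$ is

$$\frac1{2r}\sum_{j,k}\varphi_j\varphi_k\big((v_j-v_k)\cdot\xi+\eta_j-\eta_k\big)^2.$$

Since $|\nabla_x^l\varphi_j|\lesssim r^{-l}\varphi_j$, we obtain

$$\Delta_bf_r=\frac wr,\qquad|\nabla_x^2f_r|\lesssim\frac wr,\qquad|\Delta_x^2f_r|\lesssim\frac w{r^3},\qquad|\nabla_xw|\lesssim w.\tag{3.1}$$

Also $\varphi_j\varphi_k\le\exp(-|(v_j-v_k)\cdot x+b_j-b_k|/r)$. Hence, for every cube $\mathcal Q\subset\mathbb R^K$ of side $O(R)$,

$$\sup_x\int_{\mathcal Q}w(x,b)^{1/2}\,db\lesssim rR^{K-1}.\tag{3.2}$$

Fix $c\in\mathbb R^K$ and set $G(t,b)=\Gamma_r(t,b+ct)$. From now on, $f_r$, $\varphi_j$ and $w$ are evaluated at $(x,b+ct)$. By (2.4) and (2.5), $G$ is $C^2$ and

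$$\begin{aligned}\partial_t^2G={}&\frac1{2r}\sum_{j,k}\int\varphi_j\varphi_k\big|2(v_j-v_k)\cdot\nabla_xu+i(c_j-c_k)u\big|^2\\&-\int\Delta_x^2f_r\,|u|^2-\frac{2\alpha}{\alpha+2}\int\Delta_xf_r\,|u|^{\alpha+2}.\end{aligned}$$

Therefore

$$|\partial_t^2G|\lesssim\frac{1+|c|^2}r,\qquad\partial_t^2G\ge-g,\quad\text{where }\ g(t,b)=\frac Cr\int w\big(|u|^{\alpha+2}+r^{-2}|u|^2\big).\tag{3.3}$$

### 3.2. Approximate convexity

**Proposition 3.1.** *Let $\ell\ge0$, $b^0,c\in\mathbb R^K$ and $\phi(t)=\Gamma_\ell(t,b^0+ct)$. If $[t_0,t_1]\subset I$ has length $h\ge1$, then*

$$\phi(t)\le\frac{t_1-t}h\phi(t_0)+\frac{t-t_0}h\phi(t_1)+Ch^\sigma\qquad(t_0\le t\le t_1).\tag{3.4}$$

*The constant is independent of $\ell$, $b^0$, $c$ and the interval.*

*Proof.* It suffices to treat $\ell=0$. Indeed, let $Y_1,\dots,Y_K$ be independent with $\mathbb P(Y_j\le\xi)=\exp(-e^{-\xi})$. Then $\max_j(\lambda_j+Y_j)$ has the law of $\log\sum_je^{\lambda_j}+Y_1$. So $\Gamma_\ell(t,b)$ differs from $\mathbb E\,\Gamma_0(t,b+\ell Y)$ by a constant, and (3.4) is preserved by averaging.

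Choose $R=h^\sigma$ and $r=h^{1-\sigma}$. By (2.3),

$$1\le r\le R,\qquad(r/R)^{\beta\vartheta}=r^{-2}.\tag{3.5}$$

**Step 1: choice of the cut.** With $G$ as above, define for $a\in\mathcal Q=b^0+[0,R]^K$

$$\Phi(t,a)=\max_{b\in\mathbb R^K}\Big(G(t,b)-\frac{|b-a|^2}{2R}\Big).$$

The entries of $\nabla_bG$ are nonnegative and sum to $M$. So the maximum is attained, and $0\le\Phi(t,a)-G(t,a)\le M^2R/2$. Consequently

$$|\Phi(t,a)-\phi(t)|\lesssim R.\tag{3.6}$$

Every maximizer $b$ satisfies

$$a=\Theta_t(b):=b-R\nabla_bG(t,b),\qquad\nabla_b^2G(t,b)\le R^{-1}\mathrm{Id}.$$

It therefore belongs to the compact set

$$\mathcal B_t=\big\{b\in b^0+[0,(1+M)R]^K:\ \nabla_b^2G(t,b)\le R^{-1}\mathrm{Id}\big\}.$$

Taking the trace and using (3.1), we find

$$\int w|u(t)|^2\le Kr/R\qquad(b\in\mathcal B_t).\tag{3.7}$$

Let $g^*(t,a)$ be the minimum of $g(t,b)$ over the maximizers. This function is lower semicontinuous. By (3.3), $\Phi(\cdot,a)$ is a supremum of uniformly semiconvex functions, and so is semiconvex. At any time where it is twice differentiable, it is touched from below by $G(\cdot,b)-|b-a|^2/2R$ for each maximizer $b$. Thus $\partial_t^2\Phi\ge-g^*$ almost everywhere. The singular part of the second derivative of a semiconvex function is nonnegative, so the inequality also holds in distributions. It follows that

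$$\Phi(t,a)\le\frac{t_1-t}h\Phi(t_0,a)+\frac{t-t_0}h\Phi(t_1,a)+h\int_{t_0}^{t_1}g^*(\tau,a)\,d\tau.\tag{3.8}$$

**Step 2: averaging.** On $\mathcal B_t$ we have $0\le\nabla\Theta_t\le\mathrm{Id}$. By the area formula, $\Theta_t$ does not increase the volume of subsets of $\mathcal B_t$. For each $\lambda$,

$$\{a\in\mathcal Q:g^*(t,a)>\lambda\}\subset\Theta_t\big(\{b\in\mathcal B_t:g(t,b)>\lambda\}\big).$$

Integrating in $\lambda$ gives

$$\int_{\mathcal Q}g^*(t,a)\,da\le\int_{\mathcal B_t}g(t,b)\,db.\tag{3.9}$$

**Step 3: the focusing term on $\mathcal B_t$.** Set

$$\Xi(t,x)=\frac1{rR^{K-1}}\int_{\mathcal B_t}w\,db.$$

By (3.2), $\Xi\lesssim1$. By (3.1), $w$ is comparable on each unit cell to its supremum $w_{\mathsf C}$ there. For $b\in\mathcal B_t$, we use (2.1), (3.7) and $\beta\le1/2$ to get

$$\int w|u|^{2+2\beta}\l esssim\sum_{\mathsf C}\big(w_{\mathsf C}\|u\|_{L^2(\mathsf C)}^2\big)^\beta w_{\mathsf C}^{1-\beta}\|u\|_{H^1(\mathsf C)}^2\lesssim\Big(\frac rR\Big)^\beta\int w^{1/2}\big(|u|^2+|\nabla u|^2\big).$$

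Integration in $b$ and (3.2) yield $\int\Xi|u|^{2+2\beta}\lesssim(r/R)^\beta$. By Hölder's inequality and (2.2),

$$\int_{t_0}^{t_1}\!\!\int\Xi|u|^{\alpha+2}\lesssim h(r/R)^{\beta\vartheta}.$$

Together with (3.5) and (3.9), this shows

$$\frac h{R^K}\int_{t_0}^{t_1}\!\!\int_{\mathcal Q}g^*\lesssim\frac hR\int_{t_0}^{t_1}\!\!\int\Xi\big(|u|^{\alpha+2}+r^{-2}|u|^2\big)\lesssim\frac{h^2}{Rr^2}=h^\sigma.$$

Average (3.8) over $a\in\mathcal Q$ and use (3.6) to conclude. ∎

### 3.3. Monotonicity of slopes

Write $\phi[t_0,t_1]=(\phi(t_1)-\phi(t_0))/(t_1-t_0)$.

**Lemma 3.2.** *Let $[t_0,t_1],[t_2,t_3]\subset I$ have lengths $h,h'\ge1$, with $t_0\le t_2$ and $t_1\le t_3$. Then*

$$\phi[t_0,t_1]\le\phi[t_2,t_3]+C\big(h^{\sigma-1}+(h')^{\sigma-1}\big).$$

*Proof.* By (3.4), $\phi[t_0,t_0+k]\le\phi[t_0,t_0+k']+Ck^{\sigma-1}$ whenever $1\le k\le k'\le2k$. Double the interval repeatedly until it reaches $t_3$. Since $\sigma<1$, the errors form a convergent geometric series, and

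$$\phi[t_0,t_1]\le\phi[t_0,t_3]+Ch^{\sigma-1}.$$

The same argument with the right endpoint fixed gives $\phi[t_0,t_3]\le\phi[t_2,t_3]+C(h')^{\sigma-1}$. ∎

**Corollary 3.3** (Almost monotonicity)**.** *Let $\ell\ge1$, take $r=\ell$ in the definition of $\varphi_j$, and put*

$$\mathcal I_\ell(t)=\sum_j\int\varphi_j(x,b+ct)\big(v_j\cdot\mathbf p+c_j|u|^2\big).$$

*Then for all $t_1\le t_2$ in $I$,*

$$\mathcal I_\ell(t_2)\ge\mathcal I_\ell(t_1)-C(1+|c|^2)\,\ell^{-\frac{1-\sigma}{2-\sigma}}.$$

*Proof.* We have $\mathcal I_\ell=\phi'$ for $\phi(t)=\Gamma_\ell(t,b+ct)$, and $|\phi''|\lesssim(1+|c|^2)/\ell$ by (3.3). Set $h=\ell^{1/(2-\sigma)}$, so that $h/\ell=h^{\sigma-1}$. If $t_2-t_1\le h$, the bound on $\phi''$ suffices. Otherwise, replace $\phi'(t_1)$ and $\phi'(t_2)$ by $\phi[t_1,t_1+h]$ and $\phi[t_2-h,t_2]$, and apply Lemma 3.2. ∎

## 4. Asymptotic velocity and non-radiating profiles

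In this section $u$ is bounded on $[0,\infty)$. For a unit vector $e\in\mathbb R^m$, let $\Gamma^e(t,a)$ denote $\Gamma_0$ for $K=2$, the velocities $(e,0)$, and $b=(-a,0)$. Thus

$$\Gamma^e(t,a)-\Gamma^e(t,a')=\int\big[(e\cdot x-a)_+-(e\cdot x-a')_+\big]|u(t)|^2.\tag{4.1}$$

### 4.1. The velocity distribution

**Proposition 4.1.** *The limits $\Gamma^e_\infty(c)=\lim_{t\to\infty}\Gamma^e(t,ct)/t$ exist, and (1.5) holds for a measure $\mu$ on $\mathbb R^m$.*

*Proof.* Let $\phi(t)=\Gamma^e(t,ct)$. The slopes $\phi[0,t]$ are bounded, and Lemma 3.2 gives $\phi[0,t]\le\phi[0,t']+Ct^{\sigma-1}$ for $t'\ge t\ge1$. Hence they converge.

Define $\mu_t$ by $\int\zeta\,d\mu_t=\int\zeta(x/t)|u(t)|^2$. Apply (2.4) with a cutoff at scale $Lt$ to obtain

$$\mu_t(\{|v|\ge2L\})\le\int_{|x|\ge Lt}|u_0|^2+\frac CL.$$

So $(\mu_t)_{t\ge1}$ is tight. By (4.1), every limit point $\mu$ as $t\to\infty$ satisfies

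$$\int_c^{c'}\mu(\{e\cdot v>\xi\})\,d\xi=\Gamma_\infty^e(c)-\Gamma_\infty^e(c').$$

This determines every one-dimensional projection of $\mu$, and hence its Fourier transform. The limit point is therefore unique. ∎

### 4.2. The profiles do not radiate

Let $t_n\to\infty$ and $x_n\in\mathbb R^m$. The functions $u(t_n+t,x_n+x,y)$ are bounded in $L^\infty H^1\cap W^{1,\infty}H^{-1}$. Along a subsequence they converge weakly in $H^1$ for every $t$, and strongly in $L^2_{\rm loc}$ locally uniformly in $t$. The limit $U$ is a distributional solution in $L^\infty(\mathbb R;H^1)\cap C(\mathbb R;L^2)$, and it conserves mass.

**Proposition 4.2.** *If $U\ne0$, then $x_n/t_n$ converges to some $v$ with $\mu(\{v\})\ge M(U)$, and $U$ is non-radiating with velocity $v$.*

*Proof.* By tightness, $x_n/t_n$ is bounded. Pass to a subsequence along which it tends to $v$. Every closed ball of positive radius centered at $v$ then has $\mu$-measure at least $M(U)$, so $\mu(\{v\})\ge M(U)$. It remains to prove (1.4). That condition determines $v$, so it also gives convergence of the whole sequence.

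Fix $e$, $a\in\mathbb R$ and $|h|\ge1$. Set $c=e\cdot v$ and

$$\phi_n(t)=\Gamma^e\big(t,\ e\cdot x_n+a+c(t-t_n)\big).$$

Since $\Gamma^e$ is Lipschitz and $e\cdot x_n-ct_n=o(t_n)$,

$$\lim_{n\to\infty}\phi_n[0,t_n/2]=\Gamma_\infty^e(c),\qquad\lim_{T\to\infty}\phi_n[2t_n,T]=\Gamma_\infty^e(c).$$

For large $n$, the interval with endpoints $t_n$ and $t_n+h$ lies between these two intervals. Lemma 3.2 bounds its slope from both sides:

$$\limsup_n\big|\phi_n(t_n+h)-\phi_n(t_n)-h\Gamma_\infty^e(c)\big|\le C|h|^\sigma.\tag{4.2}$$

The constant does not depend on $a$. Put $\chi_L(\xi)=L^{-1}[(\xi-L)_+-(\xi-2L)_+]$ and

$$m_{n,L}(h)=\int\chi_L\big(e\cdot(x-x_n-vh)\big)|u(t_n+h)|^2.$$

Use (4.2) with $a=L$ and $a=2L$, and subtract. By (4.1),

$$\limsup_n|m_{n,L}(h)-m_{n,L}(0)|\le C|h|^\sigma/L.$$

Along a further subsequence, $m_{n,L}(0)\to m_L$ for every dyadic $L\ge1$. The numbers $m_L$ decrease to a limit $m_\infty$. For $L'\ge2L$ we have $\chi_L-\chi_{L'}\ge\mathbf 1_{[2L,L']}$. Letting $n\to\infty$ and then $L'\to\infty$, we conclude that

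$$\int_{e\cdot(x-vh)\ge2L}|U(h)|^2\le m_L-m_\infty+\frac{C|h|^\sigma}L.$$

Take $L\simeq\Lambda|h|^\sigma$, and let $e$ run through the coordinate vectors and their negatives. This proves (1.4) for $|h|\ge1$. The range $|h|\le1$ follows from $U\in C(\mathbb R;L^2)$. ∎

Propositions 4.1 and 4.2 prove Theorem 1.6(i).

### 4.3. The radiation

For real $\zeta\in C_c^\infty(\mathbb R)$, set $H(t)=\int\zeta(c)\Gamma^e(t,ct)\,dc$. This is the renormalized integral of $|u|^2$ against $tf(e\cdot x/t)$, where $f''=\zeta$. Its derivative is bounded, and (2.4)–(2.5) give

$$H''(t)=\frac1t\int\zeta\Big(\frac{e\cdot x}t\Big)\Big(|e\cdot\mathcal Du|^2-\frac{2\alpha}{\alpha+2}|u|^{\alpha+2}\Big)+O_\zeta(t^{-3}).\tag{4.3}$$

*Proof of Theorem 1.2.* **Part (i)** is Proposition 4.1.

**Part (ii).** For closed $F\subset\mathbb R$, let $a(F)=\sup_{v\in F}\mu(\{v\})$. By tightness and (1.5), the mass of $u(t)$ in any unit cell meeting $\{x/t\in F\}$ is at most $a(F)+o(1)$, uniformly in the cell. Thus (2.1), followed by Hölder's inequality and (2.2), gives

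$$\limsup_{t\to\infty}\int_{x/t\in F}|u|^3\lesssim a(F)^{1/2},\qquad\limsup_{T\to\infty}\frac1T\int_{T/2}^{3T}\!\!\int_{x/t\in F}|u|^4\lesssim a(F)^{1/3}.\tag{4.4}$$

Choose $\theta\in C_c^\infty(1/2,3)$ with $\theta\ge\mathbf 1_{[1,2]}$. Since $H(t)/t$ converges,

$$\int\theta(t/T)H''(t)\,dt=\int\theta''(\tau)\frac{H(T\tau)}T\,d\tau\longrightarrow0.$$

For $0\le\zeta\le1$, (4.3) and (4.4) therefore imply

$$\limsup_{T\to\infty}\frac1T\int_T^{2T}\!\!\int\zeta(x/t)|\mathcal Du|^2\lesssim a(\operatorname{supp}\zeta)^{1/3},\tag{4.5}$$

with a constant independent of $\zeta$.

For each $k$, choose $\delta_k\le1/k$ so that the intervals $[v_j-\delta_k,v_j+\delta_k]$, $j\le k$, are disjoint, have no atoms as endpoints, and have measure at most $\mu(\{v_j\})+1/k$. Let $F_k$ be the closure of the complement of their union. Choose $\zeta_k$ equal to $1$ on $F_k\cap[-k,k]$ and vanishing near $v_1,\dots,v_k$. Both $a(F_k)$ and $a(\operatorname{supp}\zeta_k)$ tend to zero.

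Now choose times $T_{k+1}\ge2T_k$ so large that the following hold up to an error $1/k$ beyond $T_k/2$: the convergence of $\mu_t$ on these intervals, (4.4) for $F_k$, and (4.5) for $\zeta_k$. On $[T_k,T_{k+1})$ set $\ell(t)=\delta_kt$ and $N(t)=k$. This proves Part (ii) for $q=3$. Interpolation with $L^2$ and $L^4$ gives the other exponents.

**Part (iii).** We use the usual extraction of translation profiles, as in [7]. For a bounded sequence $(f_n)$ in $H^1$, let $\eta(f_n)$ be the supremum of the $L^2$ norms of all subsequential weak limits of its $x$-translates. By (2.1) and local compactness,

$$\limsup_n\|f_n\|_3^3\lesssim\eta(f_n)\limsup_n\|f_n\|_{H^1}^2.$$

Start with $r_n^0=u(t_n)$. If $\eta(r_n^{J-1})>0$, extract a weak limit of translates $r_n^{J-1}(\cdot+x_{J,n})$ with at least half this norm, and subtract its translate to define $r_n^J$.

The remainder tends weakly to zero at every center already used, so distinct centers diverge from one another. The squared $L^2$ and $H^1$ norms decouple. After a diagonal extraction, $\eta(r_n^J)\to0$ as $J\to\infty$, which gives the bound on the remainder. Because the centers diverge, each profile is a weak limit of translates of $u(t_n)$ itself. Proposition 4.2 now applies to each of them. ∎

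## 5. Stability of multi-solitons

We follow the energy method of [15], with Corollary 3.3 as the monotonicity formula. Write $Q_j=Q_{\omega_j}$ and

$$\tau_jf=e^{i\gamma_j+iv_j\cdot x/2}f(x-X_j,y).$$

*Proof of Theorem 1.4.* **Step 1: parameters.** Fix $0<\eta<\min_j\omega_j$ so small that (1.7) holds for all $2^K$ choices $\omega_j'=\omega_j\pm\eta$. For each choice, put

$$c_j=-2\omega_j'-\tfrac12|v_j|^2.$$

There is $\kappa>0$ such that, for every choice and all $j\ne k$,

$$(v_j-v_k)\cdot v_j+c_j-c_k=\tfrac12|v_j-v_k|^2-2(\omega_j'-\omega_k')\ge\kappa.\tag{5.1}$$

Fix $\nu>0$ with $\nu\max_{j,k}|v_j-v_k|\le\kappa$. Let $\epsilon>0$ be small in terms of these parameters.

As long as $u$ is close to a sum of widely separated solitons, the implicit function theorem gives $C^1$ parameters such that

$$u=\sum_j\tau_jQ_j+\varepsilon,\qquad\langle\varepsilon,\tau_j(iQ_j)\rangle=\langle\varepsilon,\tau_j\nabla_xQ_j\rangle=0.$$

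Differentiate these conditions. The nonlinearity is locally Lipschitz from $H^1$ to $H^{-1}$, and the matrix multiplying the derivatives of the parameters is close to a fixed invertible matrix. Hence

$$|\dot X_j-v_j|+\big|\dot\gamma_j-\omega_j+\tfrac14|v_j|^2\big|\lesssim\|\varepsilon\|_{H^1}+o(1),\tag{5.2}$$

where $o(1)$ tends to zero as the separation tends to infinity.

**Step 2: bootstrap.** Let $[0,T)$ be the maximal interval on which the solution and this decomposition exist, with

$$\|\varepsilon(t)\|_{H^1}<\epsilon,\qquad|X_j(t)-x_j-v_jt|<1+\nu t.$$

By (1.6) and (5.1), on this interval

$$(v_j-v_k)\cdot X_j(t)+b_j-b_k+(c_j-c_k)t\ge L-C\qquad(j\ne k).\tag{5.3}$$

Adding the inequality with $j$ and $k$ exchanged shows that $|X_j-X_k|\gtrsim L$. For small $\epsilon,\delta$ and large $L$, (5.2) then strictly improves the bound on $X_j$.

The solution is bounded on $[0,T)$, uniformly in $\delta$, $L$ and $T$, and it extends past $T$ if $T<\infty$. In case (E) this follows from the subcritical theory. In case (W), Bernstein's inequality gives

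$$\|e^{i\tau\Delta}u(t)\|_{Z(J)}\lesssim|J|^{1/4}\sum_j\|\tau_jQ_j\|_{H^2}+\epsilon.$$

So the local theory applies on intervals of a fixed length, and Lemma 2.1 gives the $L^6$ bound. We conclude that $T<\infty$ forces $\|\varepsilon(T)\|_{H^1}=\epsilon$.

**Step 3: the localized action.** Take $\ell=\sqrt L$ in Corollary 3.3. Since $\sum_j\varphi_j=1$,

$$\mathcal S(t):=E(u)-\tfrac14\mathcal I_\ell(t)=\frac12\sum_j\int\varphi_j\Big(\Big|\nabla u-\frac i2v_ju\Big|^2+\omega_j'|u|^2\Big)-\int\frac{|u|^{\alpha+2}}{\alpha+2}.$$

Here $v_j$ has zero components in the $y$ directions. For each choice of signs,

$$\mathcal S(T)\le\mathcal S(0)+o_{L\to\infty}(1),\tag{5.4}$$

uniformly in $T$. By (5.3), $\varphi_j\to1$ locally uniformly around $X_j$ as $L\to\infty$.

**Step 4: contradiction.** Suppose there are solutions $u_n$ with $\delta_n\to0$, $L_n\to\infty$ and $T_n<\infty$. Let $\tau_{j,n}$ correspond to the parameters at time $T_n$. Along a subsequence, $\tau_{j,n}^{-1}\varepsilon_n(T_n)\rightharpoonup\varepsilon^j$ in $H^1$. Each $\varepsilon^j$ has norm $O(\epsilon)$ and satisfies the orthogonality conditions of Lemma 2.2. Write

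$$u_n(T_n)=\sum_j\tau_{j,n}(Q_j+\varepsilon^j)+r_n.$$

Then $\|r_n\|_{H^1}\lesssim\epsilon$, and $\tau_{j,n}^{-1}r_n\rightharpoonup0$ for every $j$.

The quadratic part of $\mathcal S$ decouples by weak convergence, and the last term decouples by the Brezis–Lieb lemma [1]. The quadratic part is $H^1$-coercive and $r_n$ is small. Therefore

$$\mathcal S(T_n)\ge\sum_jS_{\omega_j'}(Q_j+\varepsilon^j)+c\|r_n\|_{H^1}^2-o(1),\qquad\mathcal S(0)=\sum_jS_{\omega_j'}(Q_j)+o(1).$$

Let $\Delta_j=M(Q_j+\varepsilon^j)-M(Q_j)$, and choose the sign in $\omega_j'$ to be that of $\Delta_j$. By (5.4) and Lemma 2.2,

$$\sum_j\Big(c\|\varepsilon^j\|_{H^1}^2+\frac\eta2|\Delta_j|-C|\Delta_j|^2\Big)+c\limsup_n\|r_n\|_{H^1}^2\le0.$$

Since $|\Delta_j|\lesssim\epsilon\ll\eta$, every $\varepsilon^j$ vanishes and $r_n\to0$. This contradicts $\|\varepsilon_n(T_n)\|_{H^1}=\epsilon$.

Thus $T=\infty$ when $\delta$ and $1/L$ are small. Replacing $\epsilon$ by a fixed small multiple and using (5.2) gives the theorem. ∎

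## 6. Scattering outside finitely many rays

We work in case (E) with $\alpha\ge4/d$. Set $p=\alpha+2$ and $q=4p/(d\alpha)$. The pair $(q,p)$ is admissible, and $2<q\le p$. For $F\subset\mathbb R^d$ define

$$S(F,J)=\int_J\|u(t)\|_{L^p(x/t\in F)}^q\,dt.$$

Since $\|u(t)\|_p\lesssim1$ and $(\alpha+1)q'\ge q$,

$$\big\|\mathbf 1_{x/t\in F}|u|^\alpha u\big\|_{L^{q'}(J;L^{p'})}^{q'}+\int_J\int_{x/t\in F}|u|^p\lesssim S(F,J).\tag{6.1}$$

We use the Strichartz estimates [2] and the Christ–Kiselev lemma [3]. The latter says that an integral operator bounded from $L^{q_1}_t$ to $L^{q_2}_t$, with $q_1<q_2$ and values in Banach spaces, remains bounded after retarded truncation. In particular, inserting a Fourier multiplier bounded by $1$ in the Duhamel term does not affect the uniformity of the Strichartz constants.

For a cutoff $\chi=\chi(x/t)$,

$$(i\partial_t+\Delta)(\chi u)=-\chi|u|^\alpha u+g_\chi,\qquad g_\chi=\frac it(\nabla\chi)\cdot\mathcal Du+\frac1{t^2}(\Delta\chi)u.\tag{6.2}$$

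*Proof of Theorem 1.6(ii).* Let $m_0=m_0(A,d,\alpha)>0$ be chosen below, and let $\mathcal V=\{v:\mu(\{v\})\ge m_0\}$. This set is finite.

Let $F_0$ be a point outside $\mathcal V$ or the exterior of a large ball, and let $F_\rho$ be its closed $\rho$-neighborhood. Choose $\rho_0\le1$ with $\mu(F_{\rho_0})<m_0$. By Proposition 4.1, the mass in $\{x/t\in F_{\rho_0}\}$ is at most $m_0$ for all $t\ge T_0$, where $T_0\ge1$ is large.

**Step 1: an iteration.** Let $I\subset[T_0,\infty)$ be a bounded interval and $\lambda$ a finite absolutely continuous measure on it. Suppose that for all intervals $J\subset I$ and all $\rho_0/2\le\rho<\rho'\le\rho_0$,

$$S(F_\rho,J)^{1/q}\le C_0\big(m_0^{1/2}+S(F_{\rho'},J)^{1/q'}\big)+C_1(\rho'-\rho)^{-N}\lambda(J)^{1/2},\tag{6.3}$$

where $C_0$ depends only on $A,d,\alpha$. We claim that

$$S(F_{\rho_0/2},I)\le C(C_1,N,\rho_0)\big(1+\lambda(I)\big).\tag{6.4}$$

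Since $q>2$, we can choose $\epsilon$ with $(3C_0)^q\epsilon^{q-1}\le\epsilon/2$. Set $m_0=\epsilon^{2/q'}$. Divide $I$ into at most

$$1+\epsilon^{-1}S(F_{\rho'},I)+C(\rho'-\rho)^{-2N}\lambda(I)$$

intervals on which $S(F_{\rho'},J)\le\epsilon$ and the last term in (6.3) is at most $C_0\epsilon^{1/q'}$. On each of them $S(F_\rho,J)\le\epsilon/2$. Summing,

$$S(F_\rho,I)\le\tfrac12S(F_{\rho'},I)+C(\rho'-\rho)^{-2N}\big(1+\lambda(I)\big).$$

Iterate along radii whose gaps decrease geometrically with a ratio $\theta<1$ satisfying $\theta^{-2N}<2$. Since $S(F_{\rho_0},I)<\infty$, this gives (6.4).

**Step 2: a propagation estimate.** Take $0\le\chi\le1$, equal to $1$ on $F_\rho$ and supported in $F_{\rho'}$. Its gradient has bounded support, so $\|g_\chi\|_2\le C_{F_0}(\rho'-\rho)^{-2}/t$. The Strichartz estimate and (6.1) give (6.3) on $I=[T,2T]$ with $d\lambda=dt/t$. By (6.4) and a finite covering,

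$$\sup_{T\ge1}S(F,[T,2T])<\infty$$

for every closed $F$ disjoint from $\mathcal V$. By (6.1), $\int_1^\infty\frac{dt}t\int_{x/t\in F}|u|^p<\infty$.

Given $v\notin\mathcal V$, choose a basis of unit vectors $e$ with $e\cdot v\notin e\cdot\mathcal V$. For each of them, integrate (4.3) with $\zeta\ge0$ supported near $e\cdot v$. The nonlinear term is now integrable, and $H'$ is bounded. Thus

$$\int_1^\infty\|\mathcal Du(t)\|_{L^2(x/t\in F)}^2\,\frac{dt}t<\infty\tag{6.5}$$

for every compact $F$ disjoint from $\mathcal V$. For a free solution $e^{it\Delta}\psi_0$, the same identity bounds this integral by $C_F\|\psi_0\|_{H^1}^2$, for every compact $F$.

**Step 3: a global Strichartz bound.** Now let $F_0$ be a point. By (6.5), the measure

$$d\lambda=\mathfrak d(t)^2\,\frac{dt}t,\qquad\mathfrak d(t)=\|\mathcal Du(t)\|_{L^2(x/t\in F_{\rho_0})}+t^{-1},$$

is finite on $[T_0,\infty)$. We prove (6.3) for this measure.

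Choose cutoffs $0\le\chi,\widetilde\chi\le1$ supported in $F_{\rho'}$, with $\chi=1$ on $F_\rho$ and $\widetilde\chi=1$ near $\operatorname{supp}\chi$. Constants denoted by $C_\chi$ grow at most polynomially in $(\rho'-\rho)^{-1}$. The commutator of $\xi\cdot\mathcal D$ and $\xi\cdot x/t$ is a scalar, so

$$\|(e^{2i\xi\cdot D}-e^{i\xi\cdot x/t})f\|_2\le|\xi|\,\|\mathcal Df\|_2+t^{-1}|\xi|^2\|f\|_2.$$

Fourier inversion of $\chi$ gives

$$\|(\chi(2D)-\chi(x/t))f\|_2\le C_\chi\big(\|\mathcal Df\|_2+t^{-1}\|f\|_2\big).\tag{6.6}$$

Decompose

$$\chi(x/t)u=w_1+w_2,\qquad w_1=\chi(2D)\big(\widetilde\chi(x/t)u\big).$$

Both pieces have $L^2$ norm at most $2m_0^{1/2}$. By (6.2) and (6.6),

$$\|w_2\|_2+t\|g_\chi\|_2+t\|g_{\widetilde\chi}\|_2\le C_\chi\mathfrak d(t).\tag{6.7}$$

Consider $w_1$ first. Let $g$ be supported where $x/t\in F_{\rho_0}\setminus\operatorname{supp}\chi$, as $g_{\widetilde\chi}$ is. For $\psi_0\in L^2$ put $\psi=\widetilde\chi(2D)e^{it\Delta}\psi_0$. Then

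$$\langle\chi(2D)g,e^{it\Delta}\psi_0\rangle=\langle g,(\chi(2D)-\chi(x/t))\psi\rangle.$$

Fix $\chi_0\in C_c^\infty$ equal to $1$ on $F_{\rho_0}$. The commutator $[\chi(2D),\chi_0(x/t)]$ has norm at most $C_\chi/t$ on $L^2$. Apply (6.6) to $\chi_0(x/t)\psi$, and then the free version of (6.5). Since $\|\psi\|_{H^1}\le C_{F_0}\|\psi_0\|_2$, we obtain

$$\Big\|\int_Je^{-it\Delta}\chi(2D)g\,dt\Big\|_2\le C_\chi\Big(\int_Jt\|g\|_2^2\,dt\Big)^{1/2}.\tag{6.8}$$

As $q>2$, the Christ–Kiselev lemma gives the same bound for the retarded integral in $L^qL^p$. Together with (6.1), (6.2) and (6.7), this bounds $\|w_1\|_{L^q(J;L^p)}$ by the right side of (6.3).

For $w_2$, let $J_k=J\cap[2^k,2^{k+1}]$. The Strichartz estimate and (6.7) give

$$\|w_2\|_{L^q(J_k;L^p)\cap L^\infty(J_k;L^2)}\lesssim\inf_{J_k}\|w_2\|_2+S(F_{\rho'},J_k)^{1/q'}+C_\chi\lambda(J_k)^{1/2}.\tag{6.9}$$

On a full dyadic interval, the infimum is at most $C_\chi\lambda(J_k)^{1/2}$. On the two end intervals it is at most $2m_0^{1/2}$. Summing $q$-th powers proves (6.3). By (6.4),

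$$S(F_{\rho_0/2},[T_0,\infty))<\infty.\tag{6.10}$$

**Step 4: the free wave.** Repeat the decomposition with any $0\le\chi\le1$ supported in the interior of $F_{\rho_0/2}$, choosing $\widetilde\chi$ supported there as well. By (6.1), (6.8) and (6.10), $e^{-it\Delta}w_1(t)$ converges in $L^2$. By (6.9), with $F_{\rho_0/2}$ in place of $F_{\rho'}$, we have $w_2(t)\to0$ in $L^2$. A partition of unity shows that

$$u_\chi=\lim_{t\to\infty}e^{-it\Delta}\big(\chi(x/t)u(t)\big)$$

exists for every $\chi\in C_c^\infty(\mathbb R^d\setminus\mathcal V)$ with $0\le\chi\le1$. Moreover $\|u_\chi\|_{H^1}\le A$.

Take such cutoffs $\chi_k\uparrow\mathbf 1_{\mathbb R^d\setminus\mathcal V}$. By (1.5),

$$\|u_{\chi_k}-u_{\chi_l}\|_2^2=\int|\chi_k-\chi_l|^2\,d\mu.$$

So $u_{\chi_k}$ converges in $L^2$ to some $u_+\in H^1$. For $F=\{v:\operatorname{dist}(v,\mathcal V)\ge\delta\}$,

$$\limsup_{t\to\infty}\|u(t)-e^{it\Delta}u_+\|_{L^2(x/t\in F)}\le\|u_{\chi_k}-u_+\|_2+\Big(\int_F(1-\chi_k)^2\,d\mu\Big)^{1/2}.$$

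The right side tends to zero as $k\to\infty$. ∎

## References

[1] H. Brezis and E. Lieb. A relation between pointwise convergence of functions and convergence of functionals. *Proc. Amer. Math. Soc.*, 88, 1983.

[2] T. Cazenave. *Semilinear Schrödinger equations*. Courant Lecture Notes in Mathematics 10, 2003.

[3] M. Christ and A. Kiselev. Maximal functions associated to filtrations. *J. Funct. Anal.*, 179, 2001.

[4] J. Dereziński. Asymptotic completeness of long-range $N$-body quantum systems. *Ann. of Math.*, 138, 1993.

[5] G. M. Graf. Asymptotic completeness for $N$-body short-range quantum systems: a new proof. *Comm. Math. Phys.*, 132, 1990.

[6] Z. Hani, B. Pausader, N. Tzvetkov, and N. Visciglia. Modified scattering for the cubic Schrödinger equation on product spaces and applications. *Forum Math. Pi*, 3, 2015.

[7] T. Hmidi and S. Keraani. Blowup theory for the critical nonlinear Schrödinger equations revisited. *Int. Math. Res. Not.*, 2005.

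[8] A. D. Ionescu and B. Pausader. Global well-posedness of the energy-critical defocusing NLS on $\mathbb R\times\mathbb T^3$. *Comm. Math. Phys.*, 312, 2012.

[9] R. Jensen. The maximum principle for viscosity solutions of fully nonlinear second order partial differential equations. *Arch. Rational Mech. Anal.*, 101, 1988.

[10] H. Koch and D. Tataru. Multisolitons for the cubic NLS in 1-d and their stability. *Publ. Math. IHÉS*, 140, 2024.

[11] M. K. Kwong. Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$. *Arch. Rational Mech. Anal.*, 105, 1989.

[12] B. Liu and A. Soffer. The large time asymptotic solutions of nonlinear Schrödinger type equations. *Appl. Numer. Math.*, 199, 2024.

[13] Y. Luo. On long time behavior of the focusing energy-critical NLS on $\mathbb R^d\times\mathbb T$ via semivirial-vanishing geometry. *arXiv:2206.07346*, 2022.

[14] Y. Martel and F. Merle. Asymptotic stability of solitons for subcritical generalized KdV equations. *Arch. Ration. Mech. Anal.*, 157, 2001.

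[15] Y. Martel, F. Merle, and T.-P. Tsai. Stability in $H^1$ of the sum of $K$ solitary waves for some nonlinear Schrödinger equations. *Duke Math. J.*, 133, 2006.

[16] G. Perelman. Asymptotic stability of multi-soliton solutions for nonlinear Schrödinger equations. *Comm. Partial Differential Equations*, 29, 2004.

[17] I. Rodnianski, W. Schlag, and A. Soffer. Asymptotic stability of $N$-soliton states of NLS. *arXiv:math/0309114*, 2003.

[18] J. Satsuma and N. Yajima. Initial value problems of one-dimensional self-modulation of nonlinear waves in dispersive media. *Progr. Theoret. Phys. Suppl.*, 55, 1974.

[19] A. Soffer and X. Wu. On the large time asymptotics of Schrödinger type equations with general data. *arXiv:2203.00724*, 2022.

[20] T. Tao. On the asymptotic behavior of large radial data for a focusing non-linear Schrödinger equation. *Dyn. Partial Differ. Equ.*, 1, 2004.

[21] T. Tao. A (concentration-)compact attractor for high-dimensional non-linear Schrödinger equations. *Dyn. Partial Differ. Equ.*, 4, 2007.

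[22] M. I. Weinstein. Modulational stability of ground states of nonlinear Schrödinger equations. *SIAM J. Math. Anal.*, 16, 1985.

[23] B. Yang. Finite-time blowup for the 3D focusing cubic nonlinear Schrödinger equation. *arXiv:2611.40675*, 2026.

[24] X. Yu, H. Yue, and Z. Zhao. Global well-posedness for the focusing cubic NLS on the product space $\mathbb R\times\mathbb T^3$. *arXiv:2009.01116*, 2020.
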